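\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\sh}{\mathsf{P}}
\newcommand{\ts}{\tilde\sigma}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[Continuum limit of the Faddeev--Volkov model]
{Continuum limit of the Faddeev--Volkov model in both regimes of the modular double}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Faddeev--Volkov model is a lattice model with real spins, attached to the modular double of $U_q(\mathrm{sl}(2,\R))$, $q=e^{i\pi b^2}$. Its weights are positive for real $b$ and also for $|b|=1$, where the Liouville central charge lies between $1$ and $25$. We prove that on the antiperiodic cylinder the spins converge to the massless Gaussian free field, with exactly the Liouville normalization, for every $b$ in both regimes. The low spectrum of the transfer matrix is found with its multiplicities. No hypothesis on Bethe roots is used.
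\end{abstract}

\maketitle

\section{Introduction}

The modular double \cite{F1} joins $U_q(\mathrm{sl}(2,\R))$, $q=e^{i\pi b^2}$, to its dual, in which $b$ is replaced by $1/b$. It is the quantum group of the Liouville model with central charge $\mathsf c=1+6(b+1/b)^2$, and it has a real form in two ranges of the parameter.

Regime I: $0<b\le1$, so that $\mathsf c\ge25$.

Regime II: $|b|=1$, $0<\arg b<\pi/2$, so that $1<\mathsf c<25$.

In \cite{F2} Faddeev proposed representations peculiar to Regime II and suggested that field theory there might differ from the analytic continuation of Regime I. To examine such a question one needs a definition which does not use continuation. The Faddeev--Volkov model \cite{FV}, \cite{BMS1}, \cite{BMS2} gives one for the field on which the lattice Liouville and sinh-Gordon models \cite{FKV}, \cite{BT} are built. It is a probability measure in both regimes, and for $b\to0$ it describes discrete conformal maps. The basic problem is whether it has a conformally invariant continuum limit, and which one.

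We solve this problem on the cylinder with antiperiodic boundary condition. For every $b$ in both regimes the rescaled spin $\varphi=2\pi\sigma$ converges to the Gaussian field with action $\frac1{4\pi}\int|\nabla\varphi|^2$ (Theorem \ref{main}), and the low spectrum of the transfer matrix is that of its Fock space (Theorem \ref{spec}).

The bulk free energy was calculated in \cite{BMS1}, \cite{BMS2} by the inversion method; for our lattices Theorem \ref{spec} contains a proof of that formula. Spectral equations for the related sinh-Gordon model were studied in \cite{Z}, \cite{BT}, \cite{T}, and for $|b|=1$ in \cite{S}. General theorems on Gaussian limits of gradient models assume convexity of the potential \cite{NS}, a representation by Gaussian mixtures \cite{BS}, or a small parameter, and they do not evaluate the variance. In Regime II the potential is never convex. Among integrable models the closest results concern the six-vertex height function \cite{DKLM}, \cite{O}. We do not use them.

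Section 2 recalls the model and states the main theorem. In Section 3 we prove a functional equation for the eigenvalues. In Section 4 we deduce that the low levels are half-integers. This rigidity allows us to count them by moving $b$ to $0$. In Section 5 the same property makes a correlation function on the torus elliptic, and Liouville's theorem forces the field to be free.

\section{Warm up---weights and transfer matrix}

Put
$$
\eta=\frac{b+b^{-1}}2,\qquad \alpha=\frac{\pi b}{2\eta},\qquad \alpha'=\pi-\alpha .
$$
In both regimes $\eta>0$. In Regime I we have $0<\alpha\le\pi/2$, and in Regime II we have $\RE\alpha=\pi/2$. The letters $C,c$ denote positive constants which do not depend on the size of the lattice.

We take the noncompact dilogarithm in the form of the double sine,
$$
\log S(z)=\int_0^\infty\Big(\frac{\sinh(\eta-z)t}{2\sinh(bt/2)\sinh(t/2b)}-\frac{2(\eta-z)}t\Big)\frac{dt}t .
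$$
The following facts hold for all $\RE b>0$, see \cite{V}, \cite{FKV}. The function $S$ is meromorphic, its poles are $-mb-n/b$ with integers $m,n\ge0$, and
$$
S(z+b^{\pm1})=2\sin(\pi b^{\pm1}z)S(z),\qquad S(z)S(2\eta-z)=1 .
$$
For large $|\RE x|$ and bounded $\IM x$, locally uniformly in $b$,
\begin{equation}\label{Sas}
|S(\eta+ix)|\asymp\exp(-\pi|\RE x|\IM x).
\end{equation}
With $\hat f(t)=\int f(s)e^{2\pi ist}ds$, the function $W_u(s)=S(\eta-u+is)S(\eta-u-is)$ satisfies
\begin{equation}\label{four}
W_{\eta-u}=S(2u)\widehat W_u,\qquad 0<\RE u<\RE\eta .
\end{equation}

The normalizing factor of \cite{BMS1} is given for $|\RE u|<\eta$ by
$$
\log F(u)=\int_0^\infty\Big(\frac{\sinh 2ut}{4\sinh(bt/2)\sinh(t/2b)\cosh\eta t}-\frac{2u}t\Big)\frac{dt}t .
$$
It obeys $F(u)F(-u)=1$ and $F(\eta-u)=S(2u)F(u)$. Throughout, $\theta=\pi u/\eta$. The Boltzmann weight is $w_\theta=W_u/F(u)$. Replacing $t$ by $t/2$ in the integral for $F$, and then putting $t=\pi k/\eta$, we get
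\begin{equation}\label{logw}
\log w_\theta(s)=\int_0^\infty\!\Big(\frac{\cos(2\sqrt{\alpha\alpha'}\,sk)-1}{\sinh\alpha k\,\sinh\alpha'k}
+\frac1{4\cosh\frac{\alpha k}2\cosh\frac{\alpha'k}2\cosh\frac{\pi k}2}\Big)\frac{\sinh\theta k}k\,dk .
\end{equation}
For $0<\theta<\pi$ this is a positive even Schwartz function, and $\hat w_\theta=w_{\pi-\theta}$. In particular $w_\theta\le w_\theta(0)=\int w_{\pi-\theta}$. For positive $\theta_i$ with sum $\pi$ we have the star--triangle relation \cite{BMS1}, \cite{BMS2}
$$
\int\prod_{i=1}^3w_{\pi-\theta_i}(s_i-s)\,ds=w_{\theta_1}(s_2-s_3)\,w_{\theta_2}(s_3-s_1)\,w_{\theta_3}(s_1-s_2).
$$

We need three estimates. Dirichlet's integral, applied to \eqref{logw}, gives
\begin{equation}\label{winf}
w_\theta(s)\to e^{\pm i\pi(1/8-s^2)},\qquad \IM\theta\to\pm\infty,
\end{equation}
uniformly for $\RE\theta$ in compact subsets of $(-\pi,\pi)$. By \eqref{Sas} and \eqref{winf}, $|w_\theta(s+ih)|\le Ce^{C|h\theta|}$ for small real $h$ and $0\le\RE\theta\le\pi/2$. Cauchy's formula then gives
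\begin{equation}\label{wder}
|\partial_s^mw_\theta(s)|\le C_m(1+|\theta|)^m,\qquad 0\le\RE\theta\le\pi/2 .
\end{equation}
Finally, for $\theta$ in a compact subset of $(0,\pi)$, \eqref{Sas} shows that $(\log w_\theta)''$ is bounded in a strip around $\R$. So for small real $h$
\begin{equation}\label{wshift}
|w_\theta(s+ih)|\le e^{Ch^2}w_\theta(s).
\end{equation}

A row consists of real spins $\sigma_1,\dots,\sigma_N$, extended by $\sigma_{j+N}=\chi\sigma_j$. We take $\chi=-1$ unless the contrary is stated; $\chi=1$ is needed for one auxiliary bound. The transfer matrix is the integral operator
$$
T(\theta)(\sigma,\sigma')=\prod_{j=1}^Nw_{\pi-\theta}(\sigma_j-\sigma'_j)\,w_\theta(\sigma_{j+1}-\sigma'_j),\qquad 0<\RE\theta<\pi .
$$
The star--triangle relation implies in the usual way \cite{B} that all $T(\theta)$ commute. They also commute with the shift $(\sh\psi)(\sigma)=\psi(\sigma_2,\dots,\sigma_{N+1})$, and
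\begin{equation}\label{adj}
T(\theta)^*=\sh^{-1}T(\pi-\bar\theta).
\end{equation}
For $\chi=-1$ the $2N$ arguments of the weights are linear coordinates on $\R^{2N}$, so the kernel is a Schwartz function. Thus $L_2(\R^N)$ has an orthonormal basis of joint eigenvectors of $\sh$ and all $T(\theta)$. By the Perron--Frobenius theorem one of them, $\Omega$, is positive. For real $\theta$ its eigenvalue is $\Lambda_0(\theta)=\|T(\theta)\|$.

Now fix $\theta_*>0$ and choose for each $N$ arbitrary angles $\theta_y\in[\theta_*,\pi-\theta_*]$, $y\in\Z$. The model on the infinite cylinder is the measure under which the rows $\sigma^{y_1},\dots,\sigma^{y_2}$ have the density
$$
\Omega(\sigma^{y_1})\prod_{y=y_1}^{y_2-1}\frac{T(\theta_y)(\sigma^y,\sigma^{y+1})}{\Lambda_0(\theta_y)}\;\Omega(\sigma^{y_2}).
$$
We place the spin $\sigma_j^y$ at the point $z_{j,y}$ of the isoradial lattice
$$
z_{j,0}=\frac{2\pi j}N,\qquad z_{j,y+1}=z_{j,y}+\frac\pi N(1-e^{-i\theta_y}),
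$$
and write $\varphi_N(z_{j,y})=2\pi\sigma^y_j$. The antiperiodic Green function of $-\Delta/2\pi$ is
$$
G(z)=\log|\cot(z/4)| .
$$

\begin{theorem}\label{main}
Let $b$ belong to Regime I or II, and let $N\to\infty$. If $n$ lattice points tend to points $z_1,\dots,z_n$ with distinct imaginary parts, then the expectation of the product of $\varphi_N$ at these points tends to
$$
\sum_{\text{pairings}}\ \prod_{\{i,j\}}G(z_i-z_j).
$$
If $f$ is real and smooth, $f(z+2\pi)=-f(z)$, and $f=0$ for large $|\IM z|$, then
$$
\varphi_N(f)=\frac{2\pi^2}{N^2}\sum_y\sum_{j=1}^N\sin\theta_y\,f(z_{j,y})\varphi_N(z_{j,y})
$$
converges in law, and with all moments, to the centered Gaussian variable with variance $\iint f(z)G(z-z')f(z')\,d^2z\,d^2z'$, the integrals being over the cylinder.
\end{theorem}

\section{The functional equation}

We begin with the boundary values of $T(\theta)$. Let $g$ be a Schwartz function, and let $\psi$ be bounded together with all its derivatives. For $0<\RE\theta\le\pi/2$,
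\begin{equation}\label{pair}
\begin{gathered}
\int g\,T(\theta)\psi=\int\prod_j\hat w_\theta(r_j)\,\Psi(r)\,dr,\\
\Psi(r)=\int g(\sigma)\psi(\sigma-r)\prod_jw_\theta(\sigma_{j+1}-\sigma_j+r_j)\,d\sigma .
\end{gathered}
\end{equation}
This is the integral of the bounded function $\prod_j(1-\partial^2/4\pi^2)w_\theta$ against the Fourier transform of $\Psi/\prod_j(1+r_j^2)$, which is integrable. By \eqref{wder} it extends continuously to $\RE\theta=0$ and grows at most polynomially in $\theta$. For $\pi/2\le\RE\theta\le\pi$ the two families of weights exchange their roles. In this sense $T(0)=1$ and $T(\pi)=\sh$.

Let $\chi=-1$. For real $\theta$ we have $\|T(\theta)\|\le w_\theta(0)^{2N}$, so $T(\theta)\to1$ weakly as $\theta\downarrow0$. Hence no eigenvalue vanishes identically, and the eigenvectors are Schwartz functions. For Schwartz $g$ and $\psi$, the use of the $2N$ differences as coordinates turns \eqref{pair} into the integral of $\prod_{i=1}^{2N}w_\theta(s_i)$ against a fixed Schwartz function. By \eqref{winf} it has limits as $\IM\theta\to\pm\infty$, uniformly in the closed strip. We find $T(+i\infty)=U/\sqrt2$, where
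\begin{equation}\label{U}
U(\sigma,\sigma')=\sqrt2\,\exp\Big(2\pi i\sum_j\sigma'_j(\sigma_{j+1}-\sigma_j)\Big).
\end{equation}
This unitary operator is the Kramers--Wannier duality. It is diagonal in our basis.

For $\chi=1$ we let $T(\theta)$ act on $L_2(\R^N/\R)$, that is, on functions invariant under a common translation of the spins. The reduced kernel is again a Schwartz function. Here we only consider the Perron--Frobenius eigenvector.

In either case let $\psi$ be the eigenvector, $T(\theta)\psi=\Lambda(\theta)\psi$ and $\sh\psi=\xi\psi$. Put
$$
Q(x)=\xi^{-1/2}\Lambda(\pi/2+ix),\qquad a=\pi/2-\alpha,\qquad \vartheta=\IM\alpha .
$$
By \eqref{adj}, $Q$ is real on $\R$.

\begin{lemma}\label{wr}
The function $Q$ is meromorphic. Its only possible poles in $|\IM x|\le\pi$ are $\pm\vartheta\pm i\pi$, and
\begin{equation}\label{W}
\begin{gathered}
Q(x+i\pi/2)\,Q(x-i\pi/2)=1+\chi Y(x),\\
Y(x)=\tanh^{2N}(x/2)\,Q(x+ia)\,Q(x-ia).
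\end{gathered}
\end{equation}
\end{lemma}

Relations of this type are known for the sinh-Gordon model \cite{Z}, \cite{BT}. We derive \eqref{W} from a Baxter equation, obtained by the triangularity argument of \cite{B}, \cite{PG}.

\begin{proof}
Let $\TT(u)$ be the transfer matrix built from $W$ in place of $w$. Then
$$
\TT(u)=\kappa(u)^NT(\theta),\qquad \kappa(u)=F(u)F(\eta-u)=F(u)^2S(2u).
$$
The operator $\TT(u)$ makes sense for complex $b$ as well. Put $v=\eta-u$ and $A(u)=\sin2\pi bu$. For $\epsilon=\pm1$,
\begin{align*}
W_u(s+i\epsilon b/2)&=2\cos\pi b(u+i\epsilon s)\;W_{u+b/2}(s),\\
W_{u-b/2}(s)&=4\cos\pi b(u+is)\cos\pi b(u-is)\;W_{u+b/2}(s).
\end{align*}
Introduce the $2\times2$ matrices $c^j_{\epsilon\epsilon'}=\sin\pi b\big(u-\epsilon\epsilon'v+i\epsilon'(\sigma_j-\sigma_{j+1})\big)$ and the difference operator
$$
(\mathsf t(u)f)(\sigma)=\sum_{\epsilon\in\{\pm1\}^N}\prod_{j=1}^Nc^j_{\epsilon_j\epsilon_{j+1}}\,f(\sigma+ib\epsilon/2),\qquad\epsilon_{N+1}=\chi\epsilon_1 .
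$$
Apply it to the kernel of $\TT(u)$. We obtain $\prod_j4W_{v+b/2}(\sigma_j-\sigma_j')W_{u+b/2}(\sigma_{j+1}-\sigma'_j)$ times the trace of the product of the matrices
$$
\cos\pi b\big(v+i\epsilon(\sigma_j-\sigma'_j)\big)\;c^j_{\epsilon\epsilon'}\;\cos\pi b\big(u+i\epsilon'(\sigma_{j+1}-\sigma'_j)\big),
$$
with the flip $\epsilon\mapsto-\epsilon$ inserted if $\chi=-1$. Elementary trigonometry gives $\det c^j=-A(u)A(u-b/2)$ and
$$
\sum_{\epsilon'}c^j_{\epsilon\epsilon'}\cos\pi b\big(u+i\epsilon'(\sigma_{j+1}-\sigma'_j)\big)=A(u)\cos\pi b\big(v-i\epsilon(\sigma_j-\sigma'_j)\big).
$$
So all these matrices have the eigenvector $(1,1)$ and are simultaneously triangular. The products of their diagonal entries give
$$
\mathsf t(u)\TT(u)=A(u)^N\,\TT(u+b/2)+\chi\,(-A(u-b/2))^N\,\TT(u-b/2).
$$

Integrate this identity against $g(\sigma)\psi(\sigma')$, where $g$ is a Gaussian with $\int g\psi\ne0$. If $|b|<1$, the range $\RE b/2<\RE u<\RE(\eta-b/2)$ is not empty, and in it a shift of contours moves $\mathsf t(u)$ to $g$. The argument for \eqref{pair}, with \eqref{Sas} and \eqref{four}, shows that the resulting identity is continuous in $(b,u)$ up to the boundary of this range. So it persists on the closed range, also for $|b|=1$. Thus $k(u)=\kappa(u)^N\Lambda(\theta)$ satisfies there
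\begin{equation}\label{TQ}
t(u)k(u)=A(u)^Nk(u+b/2)+\chi\,(-A(u-b/2))^Nk(u-b/2),
\end{equation}
where $t$ is a trigonometric polynomial of degree at most $N$ in $2\pi bu$. Only the diagonal entries of $c^j$ depend on $u$, whence
\begin{equation}\label{tpar}
t(u+1/2b)=\chi(-1)^Nt(u).
\end{equation}

Equation \eqref{TQ} and Morera's theorem continue $k$ meromorphically. For $-\RE\alpha'<\RE\theta\le0$ the only zero of $A$ is $\theta=0$. So the poles of $k$ there are among $\theta=0,-\alpha,-2\alpha,\dots$ and have order at most $N$. They cancel in $\Lambda=k/\kappa^N$, since $\kappa$ has poles at these points and no zeros. If $\RE\alpha'=\pi/2$, the line $\RE\theta=-\pi/2$ can carry poles only at $-\alpha$ and $-\alpha'$. The other side of the strip is symmetric. This proves the claim about poles. By \eqref{Sas} and \eqref{winf}, $|\kappa(u)|\asymp e^{-2\pi\eta|\IM u|}$ at the ends of the enlarged strip, so the continuation preserves the polynomial growth of $\Lambda$.

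Eliminate $t$ from \eqref{TQ} at $u$ and at $u+1/2b$, using \eqref{tpar}. For
$$
D(u)=k(u)k(u+\eta)-\chi k(u+b/2)k(u+1/2b)
$$
we get $A(u)^ND(u)=(-A(u-b/2))^ND(u-b/2)$. The $N$th power of
$$
\kappa(u)\kappa(u+\eta)=S(2u)S(-2u)=-\frac1{4\sin(2\pi bu)\sin(2\pi u/b)}
$$
satisfies the same equation. Next, for $0<\RE\theta<\pi$,
$$
\log\kappa(u)=\mathrm{const}+\int_0^\infty\frac{\tanh\pi s\,\big(\cosh(\pi-2\theta)s-1\big)}{2\sinh\alpha s\,\sinh\alpha's}\,\frac{ds}s .
$$
Take boundary values at $\theta=ix$ and use $\int_0^\infty\tanh\pi s\cos2xs\,\frac{ds}s=\log\coth\frac{|x|}2$. This gives
$$
\frac{\kappa(u+b/2)\,\kappa(u+1/2b)}{\kappa(u)\,\kappa(u+\eta)}=-\tan^2\frac\theta2 .
$$
Therefore $\Lambda(\theta)\Lambda(\theta+\pi)-\chi(-\tan^2\frac\theta2)^N\Lambda(\theta+\alpha)\Lambda(\theta+\alpha')$ has period $\alpha$. It is holomorphic and of polynomial growth in $|\RE\theta|\le\RE\alpha/2$, hence constant. Its value at $\theta=0$ is $\xi$, and this is \eqref{W}.
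\end{proof}

\section{The spectrum}

Define $d(n)$ for $n\in\frac12\Z$ by $\sum_nd(n)x^n=\prod_{r=1/2,3/2,\dots}(1-x^r)^{-1}$.

\begin{theorem}\label{spec}
Let $b$ belong to Regime I or II. For large $N$ the eigenvectors fall into two classes, low and high.

The low ones carry labels $n_\pm\in\frac12\Z_{\ge0}$ with $n_++n_-\le\lfloor N^{3/5}\rfloor$, and each such pair occurs $d(n_+)d(n_-)$ times. For them, uniformly in $0\le\theta\le\pi$,
\begin{equation}\label{low}
\log\Lambda(\theta)=\frac{i\pi}N\Big[\big(n_++\tfrac1{48}\big)(1-e^{-i\theta})-\big(n_-+\tfrac1{48}\big)(1-e^{i\theta})\Big]+O(N^{-6/5}),
\end{equation}
and the eigenvalues of the shift and of the duality are
\begin{equation}\label{lowU}
\sh=e^{2\pi i(n_+-n_-)/N},\qquad U=(-1)^{2n_+}e^{i\pi(n_+-n_-)/N}.
\end{equation}
For the high ones, with $\theta_*\le\theta\le\pi-\theta_*$, any fixed $t>0$ and large $N$,
\begin{equation}\label{high}
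|\Lambda(\theta)|\le e^{-cN^{-2/5}},\qquad\sum_{\rm high}|\Lambda(\pi/2)|^{tN}\le e^{-ctN^{3/5}} .
\end{equation}
\end{theorem}

In particular $\log\Lambda_0(\theta)\sim-\pi\sin\theta/24N$. So the bulk free energy vanishes in the normalization $F$, as found in \cite{BMS1}.

Join the given $\alpha$ to $0$ by a path inside $[0,\pi/2]\cup(\pi/2+i\R_+)$. The constants in the first three steps of the proof are uniform along this path with the point $0$ removed. They do not depend on the eigenvector. By the strip we now mean $|\IM x|<\pi/2$.

\subsection*{Factorization}
The function $Q$ is bounded in the closed strip and has limits at its ends. By \eqref{W}, $Q(\pm\infty)^2=1/2$. So it has finitely many zeros $\beta_j$ in the strip. We count them with multiplicity; they are symmetric under conjugation. On $\R$ the function $Y$ is real and $|Q(x\pm i\pi/2)|^2=1-Y(x)$.

Let $\mu$ be the supremum of $|Q|$ in the strip. In Regime I we have $Y\ge0$, so $\mu\le1$. In Regime II, if $Y(x)<0$, then $Q$ has a real zero $\beta$ between $x-\vartheta$ and $x+\vartheta$. By the Schwarz lemma $|Q(y)|\le\mu|\tanh\frac{y-\beta}2|$, so that $\mu^2\le1+\mu^2\tanh^2\vartheta$. In both regimes we obtain
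\begin{equation}\label{Ybd}
\mu\le\cosh\vartheta,\qquad |Y(x)|\le C\tanh^{2N}(x/2)\le C\exp(-4Ne^{-|x|}).
\end{equation}

Put $L=\log(1-Y)$. It has at most finitely many logarithmic singularities. The Poisson--Jensen formula reads
\begin{equation}\label{PJ}
Q(x)=\pm\prod_j\tanh\frac{x-\beta_j}2\;\exp\int\frac{L(y)\,dy}{2\pi\cosh(x-y)} .
\end{equation}
We shall use the kernels
$$
K(x)=\frac1{2\pi}\sum_\pm\frac1{\cosh(x\pm ia)},\qquad \rho(x)=\sum_\pm\frac1{\sinh(x\pm ia)} .
$$
In both regimes $K$ is an even probability density. From \eqref{PJ},
\begin{equation}\label{dY}
\frac{Y'(x)}{Y(x)}=\frac{2N}{\sinh x}+\sum_j\rho(x-\beta_j)+(K'*L)(x).
\end{equation}

\subsection*{The zeros}
Let $\beta$ be a zero with $\IM\beta>0$, or a real zero different from $\pm\vartheta$. Equation \eqref{W} at $x=\beta-i\pi/2$ gives
\begin{equation}\label{B0}
\Big(\frac{\sinh\beta-i}{\sinh\beta+i}\Big)^NQ(\beta-i\alpha)\,Q(\beta-i\alpha')=1 .
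\end{equation}
Both values of $Q$ here are given by the right side of \eqref{PJ}, even if the argument is not in the strip. Indeed, $Y(\beta\pm ia)=0$. If the argument lies on the lower boundary, then $L$ vanishes at the pole of the integrand, and the formula holds by continuity. If $\beta-i\alpha'$ lies below the boundary, then \eqref{W} at $\beta-ia$ gives $Q(\beta-i\alpha')=1/Q(\beta+i\alpha)$, and the right side of \eqref{PJ} is also inverted by the shift $i\pi$. Thus
\begin{equation}\label{B}
\Big(\frac{\sinh\beta-i}{\sinh\beta+i}\Big)^N\prod_k\mathcal S(\beta-\beta_k)\,
\exp\Big(\frac1{2\pi i}\int L(y)\rho(y-\beta)\,dy\Big)=1,
\end{equation}
where $\mathcal S(z)=(\sinh z-i\sin\alpha)/(\sinh z+i\sin\alpha)$. By \eqref{B0} all factors are finite and nonzero. By conjugation \eqref{B} holds for $\IM\beta<0$ too.

We do not need the zeros to be real. It is enough to show that each of them satisfies
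\begin{equation}\label{loc}
|\IM\beta|\le\pi/6\qquad\text{or}\qquad e^{-|\RE\beta|}\le C/N .
\end{equation}
Write $\beta=s+iy$, $y>0$. If $y\ge\pi/2-\RE\alpha$, both arguments in \eqref{B0} lie in the closed strip, so
\begin{equation}\label{edge}
\Big(\frac{\cosh s-\sin y}{\cosh s+\sin y}\Big)^N\ge\mu^{-2}.
\end{equation}
This proves \eqref{loc} when $\RE\alpha\ge\pi/3$.

Let now $0<\alpha<\pi/3$. We show that all zeros are real. First we check that $-2<L\le0$. On $\R$ we have $Y=|g|^2$, where $g(x)=\tanh^N(x/2)Q(x+ia)$ maps $|\IM x|<\alpha$ into the unit disc. The Schwarz--Pick lemma gives $|L'|\le\pi/2\alpha$. If $L(x)\le-2$, then $L\le-1$ within distance $2\alpha/\pi$ of $x$. The $K$-measure of $[-2\alpha/\pi,2\alpha/\pi]$ is
$$
\frac2\pi\arctan\frac{\sinh(2\alpha/\pi)}{\sin\alpha}\ge\frac2\pi\arctan\frac2\pi>\frac13 .
$$
But $Y\le e^{K*L}$ by \eqref{PJ}, so $1-e^{-2}\le Y(x)\le e^{-1/3}$, which is false.

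Take a zero with the largest $y$ and suppose $y>0$. By \eqref{edge}, $y<\pi/2-\alpha$. The first factor in \eqref{B} has modulus less than $1$, and $|\mathcal S(\beta-\beta_k)|\le1$ for all $k$. The conjugate zero contributes
$$
\log|\mathcal S(2iy)|\le-2\min\Big(\frac{\sin2y}{\sin\alpha},\frac{\sin\alpha}{\sin2y}\Big)\le-\tan y\tan\alpha,
$$
because $\sin y<\cos\alpha$, $\cos y>\sin\alpha$ and $\cos\alpha>1/2$. The logarithm of the modulus of the last factor in \eqref{B} is $\frac12\big((P_{y-\alpha}-P_{y+\alpha})*L\big)(s)$, where $P_y(x)=\frac1\pi\RE\frac1{\cosh(x+iy)}$. In the variable $\sinh x$ the density $P_y$ is the Cauchy law of width $\cos y$. Hence
$$
\tfrac12\|P_{y-\alpha}-P_{y+\alpha}\|_1=\tfrac2\pi\arcsin(\tan y\tan\alpha)\le\tan y\tan\alpha .
$$
Since $|L+1|\le1$, the left side of \eqref{B} has modulus less than $1$. This contradiction completes the proof of \eqref{loc}.

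\subsection*{Half-integer levels}
We measure the size of an eigenvalue by
$$
\EE=\frac1N+\sum_je^{-|\RE\beta_j|}\cos\IM\beta_j+\int|L(y)|e^{-|y|}dy .
$$
By \eqref{Ybd} the positive part of $L$ contributes $O(1/N)$ to the integral. The Green function of the strip, with one argument in a compact set and the other at $\beta$, is at least $ce^{-|\RE\beta|}\cos\IM\beta$. So \eqref{PJ} gives
\begin{equation}\label{size}
-\log|\Lambda(\theta)|\ge c\,\EE-C/N,\qquad\theta_*\le\theta\le\pi-\theta_* .
\end{equation}

Suppose that $\EE$ is smaller than a suitable constant. By \eqref{loc}, $e^{-|\RE\beta_j|}\le C\EE$ for all $j$. Let $\sum_\pm$ denote summation over the zeros with $\pm\RE\beta_j>0$, and let $m_\pm$ be their number. For odd $n$ we have $|\cos ny|\le n\cos y$ on $[-\pi/2,\pi/2]$, so the symmetry of the zeros yields
\begin{equation}\label{mom}
\Big|\sum\nolimits_\pm e^{\mp n\beta_j}\Big|\le(C\EE)^n,\qquad n=1,3,5,\dots
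\end{equation}
By \eqref{Ybd}, $|L(y)|\le C\tanh^{2N}(y/2)$ for $e^{|y|}\le cN$. Splitting the integral at this point we get
\begin{equation}\label{momL}
\int|L(y)|\frac{e^{-2|y|}}{|\sinh y|}\,dy\le C\EE^3 .
\end{equation}
Choose the root $\xi^{1/2}$ so that $Q(0)>0$. Then $Q(+\infty)=(-1)^{m_+}/\sqrt2$. Expanding \eqref{PJ} with the help of \eqref{mom} and \eqref{momL}, we find for $x\in i[-\pi/2,\pi/2]$
\begin{equation}\label{exp}
\begin{gathered}
\log Q(x)=-\tfrac12(p_+e^x+p_-e^{-x})+O(\EE^3),\\
p_\pm=4\sum\nolimits_\pm e^{\mp\beta_j}-\frac2\pi\int_0^\infty L(\pm y)e^{-y}dy=O(\EE).
\end{gathered}
\end{equation}

To evaluate $p_+$ we use the dilogarithm argument of \cite{KP}. Multiply \eqref{dY} by $L$ and integrate over $(0,R)$, with $R\to\infty$. As $Y(0)=0$ and $Y(\infty)=1/2$, the left side gives
$$
-\mathrm{Li}_2(1/2)=-\pi^2/12+\tfrac12\log^22 .
$$
In $\int_0^R\!\int L(x)K'(x-y)L(y)\,dy\,dx$ the part $0<y<R$ vanishes by antisymmetry, and the part $y>R$ tends to $\frac12\log^22$. The part $y<0$ is $O(\EE^2)$. Indeed, $|K'(z)|\le Ce^{-z}$ for $z\ge1$, $\int_0^1z|K'(z)|dz\le C$, and $L=O(e^{-cN})$ on $[-1,1]$.

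For large $\RE z$ both $\rho(z)$ and $\log\mathcal S(z)$ are odd power series in $e^{-z}$. By \eqref{mom}, a term which couples the zeros on one side to $L$, or to the zeros, on the other side is $O(\EE^2)$. Since $\EE^2\le N\EE^3$, we obtain
$$
-\frac{\pi^2}{12}=4N\int_0^\infty L(y)e^{-y}dy+I+O(N\EE^3),\qquad I=\sum\nolimits_+\int_\R L(y)\rho(y-\beta_j)\,dy .
$$
Next multiply the equations \eqref{B} for all zeros with $\RE\beta_j>0$. The first factor of \eqref{B} equals $\exp(-4iN\arctan e^{-\beta})$. Also $\mathcal S(z)\mathcal S(-z)=1$ and $\mathcal S(0)=-1$. Hence
$$
4N\sum\nolimits_+e^{-\beta_j}+\frac I{2\pi}=2\pi n_++O(N\EE^3),\qquad n_+\in\frac{m_+}2+\Z .
$$
Eliminate $I$, and repeat the argument for $Q(-x)$. The result is
$$
p_\pm=\frac{2\pi}N\Big(n_\pm+\frac1{48}\Big)+O(\EE^3).
$$

Call an eigenvector low if $-\log|\Lambda(\pi/2)|\le\pi(\lfloor N^{3/5}\rfloor+\frac14)/N$. By \eqref{size} it has $\EE\le CN^{-2/5}$. Since $\Lambda(0)=1$, we have $\Lambda(\theta)=Q(i\pi/2-i\theta)/Q(i\pi/2)$, and \eqref{exp} gives \eqref{low}. The number $\xi^{1/2}=1/Q(i\pi/2)$ is a root of unity of order dividing $4N$, and it equals $e^{i\pi(n_+-n_-)/N}+o(1/N)$. So this equality is exact. Together with the value of $Q(+\infty)$ this gives \eqref{lowU}. A high eigenvector has $\EE\ge cN^{-2/5}$ by \eqref{exp}, so the first bound in \eqref{high} follows from \eqref{size}.

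\subsection*{Multiplicities}
Formula \eqref{logw} is continuous along the whole path. At $\alpha=0$ it gives $w_{\pi/2}(s)=e^{\mathsf G/\pi}e^{-\pi s^2}$, where $\mathsf G$ is Catalan's constant. As $0<w_{\pi/2}\le w_{\pi/2}(0)=\int w_{\pi/2}$, pointwise continuity implies continuity in $L_1$ and $L_2$. So for fixed $N$ the operator $T(\pi/2)$ is norm continuous in $\alpha$.

At $\alpha=0$ it is a product of Mehler kernels, one for each $r\in\Z+\frac12$ modulo $N$. A quantum of the mode $r$ multiplies the eigenvalue of $\sh$ by $e^{2\pi ir/N}$ and the singular value by $\exp(-\operatorname{artanh}|\sin\pi r/N|)$. By the Euler--Maclaurin formula, the logarithm of the largest singular value is
$$
\frac{2N\mathsf G}\pi-\frac12\sum_r\log\Big(2+2\Big|\sin\frac{\pi r}N\Big|\Big)=-\frac\pi{24N}+O(N^{-3}).
$$
Thus at $\alpha=0$ the levels are as in \eqref{low}, with multiplicities $d(n_+)d(n_-)$.

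Along the whole path the low values of $-\frac N\pi\log|\Lambda(\pi/2)|$ stay within $O(N^{-1/5})$ of $\frac1{24}+\frac12\Z$. For large $N$ they form separated clusters, and none meets the threshold in the definition of a low vector. In each eigenspace of $\sh$ the rank of the spectral projection of a cluster is then constant. Since $|n_\pm|\le CN^{3/5}$, the cluster and the value of $\sh$ determine both labels. This proves the statement on multiplicities, including $n_\pm\ge0$.

\subsection*{The high levels}
Here we use $\chi=1$. Let $T_{\rm per}$ be the operator $T(\pi/2)$ for a periodic row of $M$ spins. We claim that
\begin{equation}\label{per}
\log\|T_{\rm per}\|\le CM^{-3/4}.
\end{equation}
Let $Q$ correspond to its Perron--Frobenius vector, and put
$$
\ell(x)=\log^+|Q(x+i\pi/2)Q(x-i\pi/2)| .
$$
This function is $O(\log|x|)$ at infinity. By \eqref{W} and subharmonicity,
$$
e^\ell\le1+\tanh^{2M}(x/2)\,e^{K*\ell}.
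$$
For large $M$ the function $h=1/M+\sqrt{X_+}$, where $X=|x|-\frac34\log M$, satisfies the opposite inequality, that is, $\tanh^{2M}(x/2)\,e^{K*h-h}\le1-e^{-h}$. Indeed, for $X$ larger than a constant, Taylor's formula gives $K*h-h\le-cX^{-3/2}$. For the other $X$ we have $K*h-h\le C$ and $\tanh^{2M}(x/2)\le\exp(-cM^{1/4})$.

If $\ell-h$ had a positive maximum $\delta$, then at the maximum point the two inequalities would give $e^{h+\delta}\le1+e^\delta(e^h-1)$, which is false. So $\ell\le h$, and $\log Q(0)\le\int h(y)\,dy/(2\pi\cosh y)$. This is \eqref{per}.

For $T=T(\pi/2)$, the trace $\Tr(T^*T)^M$ is the partition function of the isotropic model on a rectangular torus, antiperiodic along the rows and periodic along the columns. Compute it by columns. The integration over the common translation of a column gives
$$
\Tr(T^*T)^M=\tfrac12\Tr\big((T_{\rm per}^*T_{\rm per})^N\mathsf C\big)\le\|T_{\rm per}\|_{\rm HS}^2\,\|T_{\rm per}\|^{2N-2},
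$$
where $\mathsf C$ reverses all spins. Integration along a spanning tree gives $\|T_{\rm per}\|^2_{\rm HS}\le w_{\pi/2}(0)^{4M}$. With $M=\lceil N^{4/7}\rceil$ we obtain from \eqref{per}
$$
\sum|\Lambda(\pi/2)|^{2M}\le\exp(CN^{4/7}),
$$
the sum being over all eigenvectors. For a high vector the remaining $tN-2M$ powers give a factor at most $e^{-ctN^{3/5}}$. Since $4/7<3/5$, the second bound in \eqref{high} follows. Theorem \ref{spec} is proved.

\section{The continuum limit}

The spectrum alone does not determine the law of the spins. We have to find their matrix elements as well.

\subsection*{Dual spins}
Let $\mathsf p_j=(2\pi i)^{-1}\partial/\partial\sigma_j$ and $\ts_{j+1/2}=-U\sigma_jU^{-1}$. By \eqref{U},
\begin{equation}\label{dual}
\ts_{j+1/2}-\ts_{j-1/2}=\mathsf p_j .
\end{equation}
For an oriented edge $e$ with weight $w$, let $\nabla_e\sigma$ be the increment of the spin, and let $J_e=-\frac1{2\pi}(\log w)'(\nabla_e\sigma)$ be the current. Multiplication of the kernel of $T=T(\theta)$ by these quantities gives the following operators:
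\begin{equation}\label{ins}
\begin{array}{c|c|c}
\text{edge}&\nabla_e\sigma&J_e\\ \hline
\sigma_j\to\sigma'_j&T\sigma_j-\sigma_jT&i(\ts_{j+1/2}T-T\ts_{j-1/2})\\
\sigma_{j+1}\to\sigma'_j&T\sigma_j-\sigma_{j+1}T&i(T\ts_{j+1/2}-\ts_{j+1/2}T)
\end{array}
\end{equation}
To check the last column, differentiate the kernel. The two currents leaving $\sigma_j$ add up to $i\mathsf p_jT$, and the two entering $\sigma'_j$ add up to $iT\mathsf p_j$. By antiperiodicity these $2N$ equations have only one solution, and by \eqref{dual} it is the one shown. Thus $J_e$ is $i$ times the dual spin to the right of $e$ minus the dual spin to its left.

Write $\hat T(\theta)=T(\theta)/\Lambda_0(\theta)$, and let $\hat T(\theta;h)$ be obtained by multiplying its kernel by $\exp(2\pi\sum_eh_e\nabla_e\sigma)$. If all $|h_e|$ are smaller than a constant, then
\begin{equation}\label{dom}
\|\hat T(\theta;h)\|\le e^{C\|h\|^2},\qquad\|h\|^2=\sum|h_e|^2 .
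\end{equation}
The proof combines duality with a complex shift, in the spirit of \cite{EL}, \cite{MS}. For imaginary $h$ our operator is $\hat T$ multiplied on both sides by exponentials of the spins. Conjugation by $U$ fixes $\hat T$ and turns these exponentials into translations. So it produces the kernel of $\hat T$ with the arguments of the weights shifted linearly in $h$. By \eqref{ins} the shifts are the numbers $\pm ih_e$, each used once. This identity extends analytically to small complex $h$. By \eqref{wshift} the new kernel is dominated by $e^{C\|h\|^2}$ times a real translate of the kernel of $\hat T$, which has norm $1$. This proves \eqref{dom}.

By Cauchy's formula, the insertion of $\sum h_e\nabla_e\sigma$ into any product of operators $\hat T(\theta_y)$ has norm at most $C\|h\|$. We apply this to three linear expressions. Put
$$
\hat\sigma_r=\frac1N\sum_je^{-2\pi irj/N}\sigma_j,\qquad r\in\Z+\tfrac12,\quad|r|\le N/2 .
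$$
\begin{enumerate}
\item[(a)] By antiperiodicity $\sigma_j$ is half a sum of $N$ differences along its row. So $\|\sigma_j\hat T\|\le C\sqrt N$ and $\|\hat T\sigma_j\|\le C\sqrt N$. The same holds for $\ts$.
\item[(b)] The difference of the values of $\hat\sigma_r$ in two rows at distance $\nu$ is a sum of increments with $\|h\|^2=\nu/N$.
\item[(c)] Within a row, $\hat\sigma_r$ is a sum of increments with coefficients $O(1/|r|)$. Average this over $\nu$ rows and use (b). Then $\hat\sigma_r$ in the first row is represented with $\|h\|^2\le C(\nu/N+N/\nu r^2)$.
\end{enumerate}

Denote the low eigenvectors by $k,l,\dots$, and put $n(k)=n_+(k)+n_-(k)$. Apply (c) with $\theta=\pi/2$ and with $\nu$ a small multiple of $N/|r|$, rounded up. By \eqref{low}, for every $\delta>0$,
\begin{equation}\label{mode}
\|\hat\sigma_rk\|^2\le C_\delta\,e^{\delta n(k)}/|r| .
\end{equation}
Let $\Pi_R$ be the projection on the low vectors with $n\le R$. By (b) with $\nu=\lceil N/R\rceil$, the operator $\hat T(\pi/2)^\nu$ commutes with $\hat\sigma_r$ up to $CR^{-1/2}$. For large $R$ its eigenvalue on a fixed $k$ is close to $1$, while its norm on the range of $1-\Pi_R$ is less than $1/2$. Hence, for large $R$ and then large $N$,
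\begin{equation}\label{tight}
\|(1-\Pi_R)\hat\sigma_rk\|\le CR^{-1/2}.
\end{equation}

\subsection*{Passage to the limit}
By Theorem \ref{spec} the eigenvectors of a given level can be indexed independently of $N$. By \eqref{mode} every sequence of $N$ has a subsequence along which all limits $s_{lk}=\lim\langle l|\sigma_0|k\rangle$ exist. We work along it. By \eqref{low} and \eqref{lowU}, moving the spin from $0$ to $z$ multiplies $s_{lk}$ in the limit by
\begin{equation}\label{move}
e^{i\Delta_+z-i\Delta_-\bar z},\qquad\Delta_\pm=n_\pm(l)-n_\pm(k).
\end{equation}
The operator $\sh^N$ reverses the spins, so $s_{lk}=0$ unless exactly one of $\Delta_+,\Delta_-$ lies in $\Z+\frac12$. We say that the element is of type $+$ or $-$ accordingly. By \eqref{lowU}, the dual spin at $z$ has the same elements of type $+$ as the spin, and the opposite elements of type $-$.

Consider a correlation function whose insertions are separated by at least $cN$ rows, and expand it in eigenvectors. By (a) and \eqref{high}, the terms which contain a high vector add up to $O(N^Ce^{-cN^{3/5}})$. On the cylinder this uses the first bound in \eqref{high}, and on an isotropic torus the second. The other terms are dominated by a convergent series, by \eqref{low}, \eqref{mode} and $d(n)=e^{O(\sqrt n)}$. So we may pass to the limit term by term. By \eqref{ins} this also applies to insertions of $N\nabla_e\sigma$ and $NJ_e$, since the error in \eqref{low} is $o(1/N)$.

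\subsection*{The equation of motion}
The main point is that the limit of the spin is harmonic. The link between an integer spectrum and elliptic correlation functions is known in conformal field theory \cite{NT}. Here it replaces a calculation of form factors.

\begin{lemma}\label{harm}
If $\Delta_+\ne0$ and $\Delta_-\ne0$, then $s_{lk}=0$.
\end{lemma}

\begin{proof}
Fix an integer $m\ge1$. Consider the isotropic model on the torus with periods $2\pi$ and $2\pi im$, antiperiodic in both directions. Its partition function is $\Tr\big(\sh^N(T^*T)^{mN}\big)$. After division by $\Lambda_0^{2mN}$ it tends to $Z=\prod_{r>0}(1+e^{-2\pi mr})^{-2}>0$. Introduce
\begin{equation}\label{Gpm}
G_\pm(z,z')=\frac1Z\sum_{\text{type }\pm}(-1)^{2n(k)}e^{-2\pi mn(k)}|s_{lk}|^2\,e^{i\Delta_+z-i\Delta_-z'} .
\end{equation}
These functions are holomorphic for $0<\IM z<2\pi m$, $0<-\IM z'<2\pi m$. The function $G_+$ has period $2\pi$ in $z'$.

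Let $e$ be an edge near $z$ with vector $\pi\omega/N$, where $\omega=\pm1\pm i$. The vector from the dual site on its left to the one on its right is $-i\pi\omega/N$. So \eqref{ins} and \eqref{move} give
\begin{equation}\label{null}
\lim\frac N\pi\,\mathbb E\big[\sigma(0)\,(\nabla_e\sigma-J_e)\big]
=2\omega\,(\partial_zG_-)(z,\bar z)+2\bar\omega\,(\partial_{z'}G_+)(z,\bar z).
\end{equation}

Now compute the same expectation by columns. This means using the coordinate $iz/m$ and rows of $mN$ spins. Along a further subsequence we obtain \eqref{null} with other functions $G^*_\pm$. They are holomorphic for $0<\RE z<2\pi$, $0<\RE z'<2\pi$, and $G_+^*$ has period $2\pi im$ in $z'$. Taking two independent values of $\omega$, we see that $\partial_{z'}G_+=\partial_{z'}G^*_+$ when $z$ lies in the open rectangle of periods and $z'=\bar z$. By analyticity the equality holds for $z$ in this rectangle and $z'$ anywhere in the conjugate one.

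Fix $z$. It follows that $\Phi(z')=\partial_{z'}G_+(z,z')$ extends to a doubly periodic function, holomorphic outside the lattice of periods. We estimate it near a lattice point. Put $y'=-\IM z'$ and $r=\Delta_+-\Delta_-$. Then
$$
|\Delta_-|\le|r|+n(k)+n_+(l),\qquad n_-(l)\ge|r|-n(k)-n_+(l).
$$
So for small $y'>0$ a term of the series for $\Phi$ is at most
$$
C|\Delta_-|\,e^{-c(n(k)+n_+(l))-y'n_-(l)}|s_{lk}|^2\le C|r|\,e^{-y'|r|}e^{-cn(k)/2}|s_{lk}|^2 .
$$
Sum over $l$ with fixed $r$ by \eqref{mode}, and then over $k$ and $r$. We get $|\Phi|\le C/y'$. The same bound holds near the opposite side, with $k$ and $l$ exchanged. The series for $G_+^*$ gives it near the two vertical sides. Hence $\Phi$ has at most a simple pole at the lattice points. An elliptic function with at most one simple pole is constant. As $\Phi$ is the derivative of a periodic function, it vanishes.

Thus the Fourier coefficients of $G_+$ with $\Delta_-\ne0$ vanish for every $m$. By \eqref{Gpm}, $Z$ times such a coefficient is a convergent power series in $-e^{-\pi m}$. Its coefficients are sums of numbers $|s_{lk}|^2$ and do not depend on $m$. So these numbers are all zero. The elements of type $-$ are treated in the same way by means of $\partial_zG_-$.
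\end{proof}

\subsection*{Proof of Theorem \ref{main}}
By Lemma \ref{harm}, the matrix of $\hat\sigma_r$ tends to $A_r+B_r$. Here $A_r$ changes $n_+$ by $r$ and preserves $n_-$, while $B_r$ changes $n_-$ by $-r$ and preserves $n_+$. The corresponding Fourier mode of $\ts$ tends to $A_r-B_r$.

On the lattice $[\sigma_i,\sigma_j]=0$ and $[\sigma_i,\mathsf p_j]=i\delta_{ij}/2\pi$ for $1\le i,j\le N$. By \eqref{mode} and \eqref{tight} the matrix elements of these relations pass to the limit. Using \eqref{dual} we get
$$
[A_r+B_r,A_s+B_s]=0,\qquad[A_r+B_r,A_s-B_s]=\frac{\delta_{r+s,0}}{4\pi^2s}.
$$
Add and subtract, and separate the terms by their effect on $(n_+,n_-)$:
$$
[A_r,A_s]=-[B_r,B_s]=\frac{\delta_{r+s,0}}{8\pi^2s},\qquad[A_r,B_s]=0 .
$$
For $r>0$ the operators $A_{-r}=A_r^*$ and $B_r=B_{-r}^*$ annihilate $\Omega$, because the labels are nonnegative.

By \eqref{move}, the limit of a correlation function at distinct heights is the vacuum expectation of the product of the operators
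$$
2\pi\sum_r\big(A_re^{irz}+B_re^{ir\bar z}\big),
$$
ordered by increasing height. It is given by Wick's rule. For $\IM z>0$ the pairing of the points $0$ and $z$ equals
$$
\sum_{r=1/2,3/2,\dots}\frac{e^{irz}+e^{-ir\bar z}}{2r}=\log|\cot(z/4)|=G(z).
$$
The answer does not depend on the subsequence, so the first assertion is proved.

For the second, write $\varphi_N(f)=N^{-1}\sum_yX_y$, where $X_y$ involves only the row $y$. It is a combination of the modes $\hat\sigma_r$ whose coefficients have a bounded sum of moduli. By (c) with $\nu=N$ and by \eqref{dom}, $\mathbb E\,e^{\pm cX_y}\le C$. So the expectations of $X_{y_1}\cdots X_{y_n}$ are uniformly bounded. In the $n$th moment of $\varphi_N(f)$, the terms with two rows closer than $\delta N$ therefore contribute $O(\delta)$. The other terms converge uniformly by the first assertion. Hence all moments tend to the Gaussian ones, and this implies convergence in law. \qed

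\section{Conclusion}

The weights in the two regimes are quite unlike each other. In Regime II the poles of the integrand in \eqref{logw} leave the imaginary axis, and $(\log w_\theta)''$ changes sign infinitely often. The continuum limit keeps no trace of this. The multiplicities in Theorem \ref{spec} show that the low states form exactly one Fock space, so no additional series of states appears for $|b|=1$.

The variance in Theorem \ref{main} was not adjusted. It is the one for which $e^{2b\varphi}$ and $e^{2\varphi/b}$ both have conformal weight $1$ with respect to the stress tensor of central charge $1+6(b+1/b)^2$. The lattice thus selects the normalization required by Liouville theory, also for $1<\mathsf c<25$.

The proof uses antiperiodicity, which removes the zero mode and ties the eigenvalue of the duality to the level. It does not cover the periodic cylinder or the Gibbs states of the infinite plane. Nor have we proved convergence of exponentials of the spins. That is the step needed to add the Liouville interaction, and it is there that a difference between the two regimes, of the kind suggested in \cite{F2}, could still appear.

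\end{document}
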